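\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[Sharp threshold for the transport of Gaussian measures]{The sharp threshold for the transport of Gaussian measures by the renormalized 1d nonlinear Schr\"odinger equation}
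\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Wick ordered nonlinear Schr\"odinger equation on the circle, with an odd power $p\ge5$, and the Gaussian measure $\mu_s$ with covariance operator $(1-\Delta)^{-s}$. We show that the transport of $\mu_s$ undergoes a transition at $s_p=\frac{p-2}{2p-2}$, which is $\frac38$ for the quintic equation. For every $s>s_p$, the measure $\mu_s$ is quasi-invariant during the lifespan of the solutions. For $s=s_p$, and in an explicit interval below $s_p$, the transported measures at different times are mutually singular. In fact, the elapsed time is then almost surely a measurable function of the solution. The transition occurs for data of infinite mass and is caused by the exact $(p+1)$-wave resonances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question of how a Hamiltonian PDE transports Gaussian measures was raised by Tzvetkov in \cite{Tz}. We study it for
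\begin{equation}\label{NLS}
 i\p_tu+\p_x^2u=\wick{|u|^{p-1}u},\qquad (t,x)\in\R\times\T,
\end{equation}
where $\T=\R/2\pi\Z$ and $p=2q-1\ge5$ is odd. Our aim is to locate the regularity at which quasi-invariance breaks down.

\subsection{Description of the problem}
Let $\mu_s$ be the law of
\[
 \phi=\sum_{k\in\Z}\frac{g_k}{\jb k^s}e^{ikx},
\]
where the $g_k$ are independent complex Gaussians with $\E|g_k|^2=1$. This measure lives on $H^{(s-\frac12)-}=\bigcap_{r<s-1/2}H^r(\T)$, and its Cameron--Martin space is $H^s$. When $s\le\frac12$ the mass of $\phi$ is infinite, and the nonlinearity has to be renormalized. Let $\Pi_n$ be the projector on $|k|\le n$, let $\kappa_n=\sum_{|k|\le n}\jb k^{-2s}$, and set
\[
 H_{a,b}(u;\kappa)=\sum_{j}(-\kappa)^jj!\binom aj\binom bj u^{a-j}\bar u^{b-j}.
\]
A solution of \eqref{NLS} is a limit, along dyadic $n$, of the smooth global solutions of
\begin{equation}\label{NLSn}
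 i\p_tu_n+\p_x^2u_n=H_{q,q-1}(u_n;\kappa_n),\qquad u_n(0)=\Pi_n\phi .
\end{equation}
For $p=5$ the right hand side is $|u_n|^4u_n-6\kappa_n|u_n|^2u_n+6\kappa_n^2u_n$. Deng, Nahmod and Yue \cite{DNY} proved that \eqref{NLS} is almost surely locally well-posed for $s>\frac12-\frac1{p-1}$.

For the quintic equation without renormalization, quasi-invariance was obtained by Bourgain \cite{B94} for $s=1$ and by Planchon, Tzvetkov and Visciglia \cite{PTV} for $s\in2\mathbb N$. Knezevitch proved it for $s>\frac32$ in \cite{K1} and for $s>\frac9{10}$ in \cite{K2}, and treated higher powers below the energy space in \cite{K3}. Both \cite{K1} and \cite{K2} ask for a sharp threshold separating quasi-invariance from mutual singularity. Such a threshold was found by Coe and Tolomeo \cite{CT} for the cubic Szeg\H{o} equation, which has no dispersion. See also \cite{Coe} for singular evolution under energy-critical and supercritical NLS, and \cite{OS,FT} for quasi-invariance below $L^2$ for cubic equations with higher order dispersion.

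\subsection{Formal computation and main results}
Consider the first Picard iterate at a frequency $|k|\sim N$. Its resonant part is a sum of about $N^{p-3}$ orthogonal Gaussian monomials, each of size $N^{-ps}$. Its contribution to the Cameron--Martin norm should therefore be
\begin{equation}\label{gamma}
 N^{s+\frac12}N^{\frac{p-3}2-ps}=N^\gamma,\qquad
 \gamma:=\frac{p-2}2-(p-1)s .
\end{equation}
The exponent $\gamma$ vanishes at $s=s_p$, where
\[
 s_p:=\frac{p-2}{2p-2}.\qquad\text{We also set}\qquad s_*:=s_p-\frac1{2p(p-1)} .
\]
The condition $s>s_*$ is equivalent to $\gamma<\frac1{2p}$, and we assume it throughout. We need precise information on the solutions, so we construct them again in this range.

\begin{prop}\label{flow}
Let $s>s_*$. There is a Borel set $\Sigma$ with $\mu_s(\Sigma)=1$ such that each $\phi\in\Sigma$ has an open interval of existence $I(\phi)\ni0$ on which $u_n(t)$ converges to a limit $\Phi(t)\phi$. The convergence holds in $C(J;H^r)$ for every compact $J\subset I(\phi)$ and every $r<s-\frac12$.
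\end{prop}

Here $I(\phi)$ is the maximal interval of existence of the nonlinear part of the solution, see Section~\ref{s:est}. Let $\Sigma_t=\{\phi\in\Sigma:t\in I(\phi)\}$, so that $\mu_s(\Sigma_t)\to1$ as $t\to0$. The \emph{transported measure} is
\[
 \mu_{s,t}:=\Phi(t)_\#(\one_{\Sigma_t}\mu_s).
\]

\begin{thm}\label{thmA}
Let $s>s_p$ and $t\in\R$. Then $\mu_{s,t}$ and $\one_{\Sigma_{-t}}\mu_s$ are mutually absolutely continuous. In particular $\mu_{s,t}\ll\mu_s$.
\end{thm}

\begin{thm}\label{thmB}
Let $s_*<s\le s_p$. There is a Borel function $\tau:\cD'(\T)\to\R\cup\{\infty\}$ such that, for every $t\in\R$,
\[
 \tau(\Phi(t)\phi)=t\qquad\text{for $\mu_s$-almost every $\phi\in\Sigma_t$.}
\]
Hence $\mu_{s,t}\perp\mu_{s,t'}$ whenever $t\ne t'$. In particular $\mu_{s,t}\perp\mu_s$ for every $t\ne0$.
\end{thm}

\begin{cor}
For the Wick ordered quintic equation, $\mu_{s,t}\ll\mu_s$ for all $t$ if $s>\frac38$, and $\mu_{s,t}\perp\mu_s$ for all $t\neq0$ if $\frac7{20}<s\le\frac38$.
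\end{cor}

The threshold $s_p$ lies exactly halfway between the probabilistic critical exponent $\frac12-\frac1{p-1}$ and the exponent $\frac12$ at which the mass becomes infinite.

We do not use the modified energies of \cite{PTV,ST,K1,K2}. Following Bourgain \cite{B96}, we write the solution, after a gauge transform, as a linear wave plus a remainder. We estimate the remainder with the divisor bound and the random tensor inequality of \cite{DNY}. Above $s_p$, the remainder belongs to $H^s$ and its derivative is Hilbert--Schmidt, so a theorem of Ramer type applies. Such theorems were used at higher regularity in \cite{Tz,OT}. At and below $s_p$, we build $\tau$ from sums over exact resonances, whose means drift linearly in time. The general idea of detecting singularity through the shifted mean of a Gaussian polynomial appears for the $\Phi^4_3$ measure in \cite{BG}.

\medskip
\noindent\textbf{Organization of the paper.}
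Section~\ref{s:red} derives the equation for the remainder. Section~\ref{s:est} states the multilinear estimates and defines the flow. Theorems~\ref{thmA} and \ref{thmB} are proved in Sections~\ref{s:above} and \ref{s:below}. Section~\ref{s:tools} collects the counting and probabilistic tools, and Section~\ref{s:proofs} proves the estimates. Appendix~\ref{s:app} contains the Cauchy theory.

\subsection{Further remarks}
\begin{rem}
Our results hold during the lifespan, and we do not prove that $I(\phi)=\R$. In particular they do not supersede the global statements of \cite{K1,K2}. The quintic equation is globally well-posed at every positive regularity \cite{XYZ}, but we know of no global theory for $s\le\frac12$. We expect singularity to persist for $\frac12-\frac1{p-1}<s\le s_*$. Our first order expansion does not reach that range.
\end{rem}

\begin{rem}
The defocusing sign is used only to say that $u_n$ is global. Wick powers of lower degree satisfy the same estimates and may be added to the equation. For $s>\frac12$, the power $|u|^{p-1}u$ is a combination of Wick powers with convergent coefficients, so the proof of Theorem~\ref{thmA} also applies to the equation without renormalization.
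\end{rem}

\section{Gauge transform and the equation for the remainder}\label{s:red}

Set $\iota_j=+$ for odd $j$ and $\iota_j=-$ for even $j$, and write $z^+=z$, $z^-=\bar z$. All sums over frequencies $\vec k=(k_0,k_1,\dots)$ are restricted by $\sum_j\iota_jk_j=0$. The \emph{resonant function} is
\[
 \Omega(\vec k)=\sum_j\iota_jk_j^2 .
\]
We call $k_0$ the \emph{output} and the other frequencies the \emph{inputs}. When $a=\phi+v$, the notation $\wick{\prod_j a_{k_j}^{\iota_j}}$ means that we expand the product and Wick order the factors coming from $\phi$ only. Let $\nu(\vec k)$ be the number of odd $j$ with $k_j=k_0$. We define
\begin{align*}
 \cP(a)_k&=\sum_{k_0=k,\ \nu=0}e^{-it\Omega}\ \wick{\prod_{j=1}^pa_{k_j}^{\iota_j}}\ ,&
 \cR_1(a)_k&=\sum_{k_0=k,\ \nu\ge2}(1-\nu)e^{-it\Omega}\ \wick{\prod_{j=1}^pa_{k_j}^{\iota_j}}\ ,\\
 \cR_2(a)_k&=-\frac{q(q-1)}{\jb k^{2s}}\sum_{k_0=k}e^{-it\Omega}\ \wick{\prod_{j=1}^{p-2}a_{k_j}^{\iota_j}}\ ,&
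 \vartheta(a)&=q\sum e^{-it\Omega}\ \wick{\prod_{j=1}^{p-1}a_{k_j}^{\iota_j}}\ ,
\end{align*}
where $\vartheta$ has no output index. Put $\cN=\cP+\cR_1+\cR_2$. We will solve
\begin{equation}\label{eqv}
 i\p_tv=\cN(\phi+v),\qquad v(0)=0,\qquad \theta(t)=\int_0^t\vartheta(\phi+v)\,dt',
\end{equation}
and define
\begin{equation}\label{Phi}
 \Phi(t)\phi=e^{-i\theta(t)}e^{it\p_x^2}(\phi+v(t)).
\end{equation}

To explain this, write $u_n=e^{-i\theta_n}e^{it\p_x^2}(\Pi_n\phi+v_n)$, with
\[
 \theta_n(t)=\frac q{2\pi}\int_0^t\!\int_\T H_{q-1,q-1}(u_n;\kappa_n)\,dx\,dt'.
\]
The polynomials $H_{a,b}(\cdot;\kappa_n)$ obey the binomial formula, and they give Wick products when applied to $e^{it\p_x^2}\Pi_n\phi$. So \eqref{NLSn} becomes an equation for $v_n$ with two terms: the full Wick sum of degree $p$, and $-\theta_n'(\Pi_n\phi+v_n)$. To the second one we apply
\[
 \phi_k\,\wick{F(\phi)}\ =\ \wick{\phi_kF(\phi)}+\jb k^{-2s}\,\wick{\p F/\p\bar\phi_k}\ .
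\]
The first term in this identity changes the coefficient of the Wick sum from $1$ to $1-\nu$. The second produces $\cR_2$. Thus $(v_n,\theta_n)$ solves \eqref{eqv} with $\phi$ replaced by $\Pi_n\phi$ and $\cR_2$ by $\Pi_n\cR_2$.

Finally, for $U=e^{i\alpha}e^{it_0\p_x^2}$, and displaying the time variable, we have
\begin{equation}\label{cov}
 \cN(t,Ua)=U\cN(t+t_0,a),\qquad\vartheta(t,Ua)=\vartheta(t+t_0,a).
\end{equation}

\section{The multilinear estimates and the definition of the flow}\label{s:est}

The letter $c$ denotes small positive constants depending only on $p$ and $s$. We fix $0<\eta\ll c$ and set
\[
 \sigma=s-\gamma_+-\eta,\qquad\rho=s-\gamma_++\eta,\qquad \gamma_+=\max(\gamma,0).
\]
We then fix $\frac12<b<b'$ with $b'-\frac12\ll c\eta$, and finally $0<\eps_0\ll b'-\frac12$. For an interval $J$, let $X(J)=H^b(J;H^\sigma)$.

Let $B_1=\{|k|\le1\}$ and $B_N=\{N/2<|k|\le N\}$ for dyadic $N\ge2$. Take one of $\cP,\cR_1,\cR_2,\vartheta$, and declare each input to be either \emph{random}, that is, filled by $\phi$, or \emph{free}. We allow one of the random inputs to be filled by an independent copy $\phi'$ of $\phi$. Restrict the sum to $k_j\in B_{N_j}$ and $\Omega=m$, and drop the factor $e^{-itm}$. The result is a real multilinear map $\cT_{\vec N,m}$ of the $\ell\ge0$ free inputs, which we call a \emph{block}. We write
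\[
 N=\max_jN_j,\qquad L=\text{the second largest $N_j$ among the inputs}.
\]
For a random quantity $Y$, the notation $Y\preceq A$ means that $(\E|Y|^r)^{1/r}\le C_{r,\eps}N^\eps A$ for all $r<\infty$ and $\eps>0$.

\begin{prop}\label{block}
Let $\beta\in\{\sigma,\rho\}$, and let $\|\cT_{\vec N,m}\|$ be the norm from $(H^\sigma)^\ell$ to $H^\beta$ (to $\C$ for $\vartheta$). Uniformly in $m$:
\begin{enumerate}
\item[(a)] $\|\cT_{\vec N,m}\|\preceq N^{-c}$ for $\cR_1$, $\cR_2$ and $\vartheta$;
\item[(b)] $\|\cT_{\vec N,m}\|\preceq N^{\beta-\sigma}L^{-c}$ for $\cP$, if $\gamma<0$ or $\ell\ge1$;
\item[(c)] $\|\cT_{\vec N,m}\|\preceq N^{-\eta}$ for $\cP$, if $\gamma\ge0$, $\ell=0$ and $\beta=\sigma$.
\end{enumerate}
The same bounds hold if the summands are multiplied by a deterministic symbol bounded by $1$.
\end{prop}

Let $\Xi(\phi,\phi')\ge1$ be the least constant such that every block is bounded by $\Xi N^{\eps_0}$ times the right hand side above, and $|\phi_k|+|\phi_k'|\le\Xi\jb k^{-s+\eps_0}$ for all $k$. There are $O(N^3)$ nonzero blocks with a given $N$, so $\Xi$ has finite moments of all orders. Therefore
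\[
 \Sigma=\{\phi\in H^{(s-\frac12)-}:\ \E_{\phi'}\,\Xi(\phi,\phi')^r<\infty\text{ for all }r\}
\]
has full measure. We now restore the time dependence by setting $\cT_{\vec N}=\sum_me^{-itm}\cT_{\vec N,m}$.

\begin{prop}\label{time}
There is $\delta>0$ such that, if $|J|\le1$ and the free inputs lie in the unit ball of $X(J)$, then
\begin{align}
 \|\cT_{\vec N}\|_{H^{b'-1}(J;H^\sigma)}&\lesssim\Xi^pN^{-\delta},\label{t1}\\
 \Big\|\int_J\cT_{\vec N}\,dt\Big\|_{H^\rho}&\lesssim\Xi^pN^{-\delta}.\label{t2}
\end{align}
The only exception is that \eqref{t2} is not claimed for $\cP$ when $\gamma\ge0$ and $\ell=0$. For $\vartheta$, the spatial norms are replaced by the modulus.
\end{prop}

Both propositions are proved in Section~\ref{s:proofs}. For $\phi\in\Sigma$ they define $\cN(\phi+v)$ and $\vartheta(\phi+v)$ as convergent sums over $\vec N$, which are polynomials in $v\in X(J)$. By Appendix~\ref{s:app}, equation \eqref{eqv} has a unique maximal solution which is locally in $X$. Its interval of definition is $I(\phi)$, and $\Phi(t)\phi$ is given by \eqref{Phi}. By \eqref{t2}, for every $t\in I(\phi)$,
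\begin{equation}\label{smooth}
 v(t)\in H^\rho\quad\text{if }\gamma<0,\qquad\qquad
 v(t)+i\int_0^t\cP(\phi)\,dt'\in H^\rho\quad\text{if }\gamma\ge0 .
\end{equation}

\begin{lem}\label{inv}
The set $\Sigma$ is invariant under $e^{i\alpha}e^{it_0\p_x^2}$. If $\gamma<0$, it is also invariant under translation by $h\in H^s$. In that case, if $v$ is the remainder associated with $\phi+h$, then $y=h+v$ is the maximal solution of $i\p_ty=\cN(\phi+y)$, $y(0)=h$.
\end{lem}

\begin{proof}
Apply $e^{i\alpha}e^{it_0\p_x^2}$ to both $\phi$ and $\phi'$. Since $\Omega=m$ is fixed in a block, this only multiplies its output and its free inputs by unimodular Fourier multipliers. So $\Xi$ is unchanged.

A block at $\phi+h$ is a sum of blocks at $\phi$ in which some random inputs have become free and are filled by $h\in H^s\subset H^\sigma$. When $\gamma<0$, the bounds (a) and (b) do not depend on $\ell$. Since also $|h_k|\le\|h\|_{H^s}\jb k^{-s}$, we get $\phi+h\in\Sigma$. The same expansion gives the last assertion.
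\end{proof}

\section{Transport of Gaussian measures above the threshold}\label{s:above}

In this section $s>s_p$, so $\gamma<0$ and $\rho>s$. We use the following extension of the theorems of Ramer \cite{Ra} and Kusuoka \cite{Ku}.

\begin{thm}[{\cite[Chapter 3]{UZ}}]\label{ramer}
Let $(W,H,\mu)$ be an abstract Wiener space, and let $w:W\to H$ be Borel. Assume that, for every $\phi$, the map $h\mapsto w(\phi+h)$ is Fr\'echet differentiable on $H$, and that its derivative is Hilbert--Schmidt and continuous in the Hilbert--Schmidt norm. Let $M$ be the set of $\phi$ where $\mathrm{Id}+Dw(\phi)$ is invertible. Then $(\mathrm{Id}+w)_\#(\one_M\mu)\ll\mu$.
\end{thm}

We take $W=H^r$ with $r<s-\frac12$, and $H=H^s$ viewed as a real Hilbert space. Fix $t$, say $t>0$, and let $X=X([0,t])$. We write $v^\phi$ for the solution of \eqref{eqv}.

\begin{lem}\label{HS}
Let $\phi\in\Sigma_t$. Near $h=0$, the map $h\mapsto v^{\phi+h}(t)$ is $C^1$ from $H^s$ to $H^s$. Its derivative is Hilbert--Schmidt and continuous in the Hilbert--Schmidt norm. Moreover, $\mathrm{Id}+Dv^\phi(t)$ is invertible.
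\end{lem}

\begin{proof}
Let $\cD(y)=-i\int_0^{\,\cdot}\cN(\phi+y)\,dt'$. By Proposition~\ref{time}, $y\mapsto\cD(y)$ and $y\mapsto\cD(y)(t)$ are continuous polynomials from $X$ to $X$ and from $X$ to $H^s$, respectively. By Lemma~\ref{inv}, $y=h+v^{\phi+h}$ solves $y=h+\cD(y)$. It depends smoothly on $h$, by Proposition~\ref{cauchy}. Put $\cA=D\cD(y)$. The operator $\mathrm{Id}-\cA$ is invertible on $X$, and the derivative $\zeta$ of $v^{\phi+h}$ in a direction $f\in H^s$ satisfies
\begin{equation}\label{der}
 \zeta=(\mathrm{Id}-\cA)^{-1}\cA f,\qquad\zeta(t)=(\cA f)(t)+(\cA\zeta)(t),
\end{equation}
where $f$ is regarded as constant in time.

A bounded real-linear map $A$ from $H^s$ to a Hilbert space satisfies
\[
 \|A\|_{\rm HS}^2=2\sup_n\E\|A\Pi_n\phi'\|^2 .
\]
For dyadic $n$, $\cA\Pi_n\phi'$ is the time integral of a partial sum of blocks with one input filled by $\phi'$. Proposition~\ref{time} and the definition of $\Sigma$ thus show that $f\mapsto\cA f\in X$ and $f\mapsto(\cA f)(t)\in H^s$ are Hilbert--Schmidt. These bounds are multilinear in the free inputs, so both operators depend continuously on $y\in X$ in the Hilbert--Schmidt norm. By \eqref{der}, the same is true of $f\mapsto\zeta(t)$.

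Finally, $f+\zeta$ solves the linearized equation with initial value $f$. If it vanishes at time $t$, then $f=0$ by backward uniqueness. So $\mathrm{Id}+Dv^\phi(t)$ is injective, and it is invertible by the Fredholm alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
\underline{Step 1: the map $T(\phi)=\phi+v^\phi(t)$.}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R>0$, set
\[
 w_R(\phi)=\chi\big(\|v^\phi\|_X^2/R\big)\,v^\phi(t)\quad\text{on }\Sigma_t,\qquad w_R=0\quad\text{elsewhere}.
\]
Fix $\phi\in\Sigma$. By Proposition~\ref{cauchy}, the set of $h\in H^s$ such that $\phi+h\in\Sigma_t$ is open, and its subset where $\|v^{\phi+h}\|_X^2\le2R$ is closed in $H^s$. Differentiating the cutoff adds only a continuous operator of rank one. The complement of $\Sigma$ is invariant under translation by $H^s$. So Lemma~\ref{HS} shows that $w_R$ satisfies the assumptions of Theorem~\ref{ramer}, and that $M$ contains $\{\phi\in\Sigma_t:\|v^\phi\|_X^2<R\}$. Letting $R\to\infty$, we obtain $T_\#(\one_{\Sigma_t}\mu_s)\ll\mu_s$.

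\underline{Step 2: the phase.}
Let $A$ be a $\mu_s$-null set, and put
\[
 F(a)=\frac1{2\pi}\int_0^{2\pi}\one_A(e^{i\alpha}e^{it\p_x^2}a)\,d\alpha .
\]
The measure $\mu_s$ is invariant under $e^{i\alpha}e^{it\p_x^2}$, so $F=0$ almost everywhere. By \eqref{cov}, the set $\Sigma_t$ is invariant under rotations, and $\Phi(t)(e^{i\alpha}\phi)=e^{i\alpha}\Phi(t)\phi$. Averaging in $\alpha$ removes the phase in \eqref{Phi}. Hence, by Step 1,
\[
 \mu_{s,t}(A)=\int_{\Sigma_t}F(T\phi)\,d\mu_s(\phi)=0 .
\]
The same argument applies to negative times.

\underline{Step 3: equivalence.}
Let $\phi\in\Sigma_t$ and $U=e^{-i\theta(t)}e^{it\p_x^2}$. Then $\Phi(t)\phi=U\phi+Uv(t)$ belongs to $\Sigma$, by \eqref{smooth} and Lemma~\ref{inv}. By \eqref{cov}, the function $Uv(t+\cdot)$ solves $i\p_ty=\cN(U\phi+y)$. Lemma~\ref{inv} then gives
\[
 I(\Phi(t)\phi)=I(\phi)-t,\qquad\Phi(t')\Phi(t)\phi=\Phi(t+t')\phi .
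\]
So $\Phi(t):\Sigma_t\to\Sigma_{-t}$ is a bijection with inverse $\Phi(-t)$. By Step 2, preimages of null sets under both maps are null. This proves the theorem.
\end{proof}

\section{Transport of Gaussian measures at and below the threshold}\label{s:below}

In this section $s_*<s\le s_p$. Thus $\gamma\ge0$, $\sigma=s-\gamma-\eta$ and $\rho=s-\gamma+\eta$.

\subsection{A family of resonances}
Given intervals $I_0,\dots,I_p$, let
\[
 \Gamma_N=\Big\{\vec k\in\Z^{p+1}:\ k_j\in NI_j,\ \sum_j\iota_jk_j=0,\ \Omega(\vec k)=0\Big\}.
\]

\begin{lem}\label{res}
There are disjoint compact intervals $I_0,\dots,I_p\subset(0,\infty)$ such that $\sum_j\iota_j\xi_j^{2s}$ does not vanish on $\prod_jI_j$, and $|\Gamma_N|\gtrsim N^{p-2}$ for large $N$.
\end{lem}

\begin{proof}
For $a\in\mathbb Q^q\setminus\{0\}$ with $\sum a_i=0$, consider the reflection $R_ax=x-2(a\cdot x)a/|a|^2$. It preserves $\sum x_i$ and $\sum x_i^2$. For $a=(1,-2,1,0,\dots,0)$, it sends $x=(1,5,6,1,\dots,1)$ to $y=(2,3,7,1,\dots,1)$. The function
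\[
 \alpha\longmapsto1-2^\alpha-3^\alpha+5^\alpha+6^\alpha-7^\alpha
\]
has at most three real zeros, by Descartes' rule of signs for exponential sums. These zeros are $0,1,2$. Since $0<2s<1$, we get $\sum x_i^{2s}\ne\sum y_i^{2s}$.

Perturb $a$, keeping it rational with sum zero, so that all $a_i\ne0$. As $q\ge3$, the $2q$ coordinates of $(x,R_ax)$ are then distinct linear forms in $x$. After perturbing $x$, these coordinates are distinct and positive, and the two sums of $2s$-th powers remain different. Choose small disjoint intervals around them, with odd indices for $x$ and even indices for $R_ax$.

Let $V$ be a sufficiently small cube around $x$, and let $E=NV\cap\Z^q\cap R_a^{-1}\Z^q$. Since $R_a$ is rational, $|E|\gtrsim N^q$. The map $k\mapsto(\sum k_i,\sum k_i^2)$ takes $O(N^3)$ values on $E$. By Cauchy--Schwarz, it takes the same value at $\gtrsim N^{2q-3}=N^{p-2}$ pairs $(k,k')\in E^2$. Each such pair gives an element $(k,R_ak')$ of $\Gamma_N$.
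\end{proof}

With these intervals, we define
\[
 S_N(a)=N^{2s}\sum_{\Gamma_N}\prod_{j=0}^pa_{k_j}^{\iota_j},\qquad
 m_N=q!\,(q-1)!\,N^{2s}\sum_{\Gamma_N}\Big(\sum_{j=0}^p\iota_j\jb{k_j}^{2s}\Big)\prod_{j=0}^p\jb{k_j}^{-2s}.
\]
The frequencies in each summand are distinct, so $\E S_N(\phi)=0$ and the monomials are orthogonal. For large $N$, the terms of $m_N$ all have the same sign, and
\begin{equation}\label{mN}
 |m_N|\sim\E|S_N(\phi)|^2\sim N^{4s-2s(p+1)}|\Gamma_N|\gtrsim N^{2\gamma}\ge1 .
\end{equation}
Also, $S_N$ is invariant under rotations and under the linear flow. Therefore
\begin{equation}\label{SN}
 S_N(\Phi(t)\phi)=S_N(\phi+v(t)).
\end{equation}

\subsection{The drift}
\begin{prop}\label{drift}
Fix $t\in\R$. For almost every $\phi\in\Sigma_t$, as $N\to\infty$ along dyadic integers,
\[
 S_N(\Phi(t)\phi)=S_N(\phi)-it\,m_N+O(N^{2\gamma-\eta/4}).
\]
\end{prop}

\begin{proof}
\underline{Step 1: derivatives of $S_N$.}
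We claim that
\begin{equation}\label{DS}
 \|DS_N(\phi)\|_{H^\rho\to\C}+\sum_{j=2}^{p+1}\|D^jS_N(\phi)\|_{(H^\sigma)^j\to\C}\preceq N^{2\gamma-\eta}.
\end{equation}
Lemma~\ref{count} gives $|\Gamma_N|\lesssim_\eps N^{p-2+\eps}$. By Lemma~\ref{tensor}(i), the first term is therefore
\[
 \preceq N^{2s-ps+\frac{p-2}2-\rho}=N^{2\gamma-\eta}.
\]
For $j\ge2$, regard one of the $j$ free slots as the output, conjugating if necessary. We obtain $O(1)$ blocks of $\cP$ with a bounded symbol, with $\ell\ge1$ and $L\sim N$. Apply Proposition~\ref{block}(b) with $\beta=\sigma$. Pairing two functions of $H^\sigma$ at frequency $N$ gives a factor $N^{-2\sigma}$. The total is $N^{2s-2\sigma-c}=N^{2\gamma+2\eta-c}$, which proves \eqref{DS}.

\underline{Step 2: the first Picard iterate.}
Let $v_1=-i\int_0^t\cP(\phi)\,dt'$ and $G_N=DS_N(\phi)v_1$. Fix $\vec k\in\Gamma_N$, and consider the term of $G_N$ in which $v_1$ occupies the slot $j$. By orthogonality of Wick products, the only contributions to its expectation come from the $q!\,(q-1)!$ orderings of the other $p$ frequencies. These orderings have $\Omega=0$ and $\nu=0$. Thus
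\[
 \E\Big[(v_1)_{k_j}^{\iota_j}\prod_{l\ne j}\phi_{k_l}^{\iota_l}\Big]=-i\,\iota_j\,t\,q!\,(q-1)!\prod_{l\ne j}\jb{k_l}^{-2s}.
\]
Summing over $j$ and $\vec k$ gives $\E G_N=-it\,m_N$.

For $h\in H^s$, we have
\[
 DG_N\,h=D^2S_N(\phi)(h,v_1)+DS_N(\phi)(Dv_1\,h).
\]
The quantities $\|v_1\|_{H^\sigma}$ and $\|Dv_1\|_{H^s\to H^\rho}$ have finite moments of all orders, by Proposition~\ref{time}. Here we may use \eqref{t2}, because $Dv_1$ has a free input. We apply the Gaussian Poincar\'e inequality to the dyadic partial sums defining $G_N$ and pass to the limit. Together with \eqref{DS}, this gives
\begin{equation}\label{var}
 \E|G_N+it\,m_N|^2\lesssim\E\|DG_N\|_{H^s\to\C}^2\lesssim N^{4\gamma-\eta}.
\end{equation}

\underline{Step 3: conclusion.}
By \eqref{SN} and Taylor's formula, with $v=v(t)$,
\[
 S_N(\Phi(t)\phi)=S_N(\phi)+G_N+DS_N(\phi)(v-v_1)+\sum_{j=2}^{p+1}\frac1{j!}D^jS_N(\phi)(v,\dots,v).
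\]
We have $v\in H^\sigma$, and $v-v_1\in H^\rho$ by \eqref{smooth}. The result follows from \eqref{DS}, \eqref{var} and the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\Lambda$ be a large power of $2$. Then the variables $S_{\Lambda^j}(\phi)$, $j\ge1$, involve disjoint sets of frequencies, so they are independent. Define
\[
 \tau(a)=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\frac{i\,S_{\Lambda^j}(a)}{m_{\Lambda^j}}
\]
when the limit exists and is real, and $\tau(a)=\infty$ otherwise. By \eqref{mN}, the variables $S_{\Lambda^j}(\phi)/m_{\Lambda^j}$ are centered and have bounded variances, including when $\gamma=0$. The strong law of large numbers gives $\tau(\phi)=0$ almost surely. Proposition~\ref{drift} and \eqref{mN} then give $\tau(\Phi(t)\phi)=t$ almost surely on $\Sigma_t$. So $\mu_{s,t}$ is carried by $\{\tau=t\}$, and these sets are disjoint.
\end{proof}

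\section{Tools for the multilinear estimates}\label{s:tools}

\subsection{Deterministic tools}
We denote by $N_{(1)}\ge N_{(2)}\ge\cdots$ the rearrangement of a family of dyadic integers. A \emph{pairing} is an equality $k_i=k_j$ between frequencies of opposite signs $\iota_i=-\iota_j$.

\begin{lem}[Counting bound]\label{count}
Fix any finite family of signs $\iota_j$, dyadic integers $N_j\le N$, and $a,a'\in\Z$. The number of families $k_j\in B_{N_j}$ without pairing such that $\sum\iota_jk_j=a$ and $\sum\iota_jk_j^2=a'$ is
\[
 \lesssim_\eps N^\eps\prod_{i\ge4}N_{(i)} .
\]
\end{lem}

\begin{proof}
After fixing the variables of smallest sizes, at most three remain. One variable is determined by the linear equation. Two variables admit at most two solutions, because they are not paired.

For three variables we may assume $|a|\lesssim N$ and $|a'|\lesssim N^2$. With signs $(+,-,+)$, we have
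\[
 2(k_1-k_2)(k_3-k_2)=a^2-a',
\]
and the left hand side is nonzero. With signs $(+,+,+)$, the differences $x=k_1-k_2$ and $y=k_2-k_3$ satisfy $2(x^2+xy+y^2)=3a'-a^2$. The divisor bounds in $\Z$ and $\Z[e^{2\pi i/3}]$ give $O(N^\eps)$ choices for the differences. The linear equation then determines the triple.
\end{proof}

\subsection{Some properties of Gaussian measures}
Let $h$ be a tensor whose indices are partitioned into two sets $A$ and $B$. We write $\|h\|_{A\to B}$ for the norm of the corresponding operator $\ell^2_{k_A}\to\ell^2_{k_B}$. This norm is at most $\|h\|_{\ell^2}$, and it bounds the norm of $h$ as a multilinear form on $\ell^2$. It is also monotone with respect to pointwise majorization by nonnegative tensors.

Part (ii) of the next lemma is the random tensor estimate \cite[Proposition 4.14]{DNY}, stated for Wick products. We recall the short proof by decoupling, for which see \cite{Ka}.

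\begin{lem}\label{tensor}
Let $h$ be a tensor supported in $|k_j|\le N$, with index set $D\sqcup G$. Let
\[
 Y_{k_D}=\sum_{k_G}h_{k_Dk_G}\ \wick{\prod_{j\in G}g_{k_j}^{\iota_j}}\ ,
\]
where some of the factors may come from an independent sequence $(g'_k)$. Then:
\begin{enumerate}
\item[(i)] $\|Y\|_{\ell^2}\preceq\|h\|_{\ell^2}$;
\item[(ii)] $\|Y\|_{D_1\to D_2}\preceq\max_{G=G_1\sqcup G_2}\|h\|_{D_1\cup G_1\to D_2\cup G_2}$ for every partition $D=D_1\sqcup D_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the orthogonality of Wick products and the Wiener chaos estimate. For (ii), let $n=|G|$. Write the whole Gaussian family as $g=n^{-1/2}\sum_{j\in G}g^{(j)}$, with independent copies $g^{(j)}$. Then
\[
 \E\Big[\prod_{j\in G}(g^{(j)}_{k_j})^{\iota_j}\,\Big|\,g\Big]=n^{-n/2}\ \wick{\prod_{j\in G}g_{k_j}^{\iota_j}}\ .
\]
By Jensen's inequality, it suffices to treat products of independent copies. Apply the noncommutative Khintchine inequality \cite{LP} in the Schatten class of exponent $r$, successively to each copy. Each application attaches one index of $G$ either to the rows or to the columns. The resulting Schatten norms are at most $CN^{C/r}$ times the operator norms. It remains to take $r$ large.
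\end{proof}

\section{Proofs of the multilinear estimates}\label{s:proofs}

Set $d=(\frac12-s)_+$ and $e=(\frac12-\sigma)_+$. Since $\gamma<\frac1{2p}$ and $\eta$ is small, we have
\begin{equation}\label{num}
\begin{aligned}
 &(p-1)e\le\tfrac12-c&&\text{if }\gamma<0,\\
 &(p-1)d=\tfrac12+\gamma,\quad p(\gamma+\eta)\le\tfrac12-c,\quad(p-1)e\le1-c&&\text{if }\gamma\ge0.
\end{aligned}
\end{equation}
In both cases $\sigma\ge\frac14+c$.

\subsection{The estimates on blocks}
\begin{proof}[Proof of Proposition~\ref{block}]
We normalize all functions in $\ell^2$. The output then carries the weight $N_0^\beta$, a free input carries $N_j^{-\sigma}$, and a random input carries $N_j^{-s}\le N_j^{-\sigma}$. We apply Lemma~\ref{tensor}, with $G$ the set of random inputs, and we omit factors $N^\eps$. Only the absolute value of the symbol is used.

\underline{Step 1: pairings in $\cP$.}
For each $\vec k$, select a maximal collection of disjoint pairings among the inputs. Split the tensor according to this collection, and call the remaining indices the \emph{core}. The core contains the output. It has no pairing, because $\nu=0$. It has equally many signs $+$ and $-$, and it satisfies both constraints. So it has at least four indices.

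Each piece is majorized by the tensor product of the indicator functions of the pairings and of the core. A pair of size $N_j$ contributes at most
\[
 N_j^{1/2}N_j^{-2\sigma}\le N_j^{-c}
\]
to each norm in Lemma~\ref{tensor}. From now on, $N_{(i)}$ refers to the core. Write $K=N_{(1)}\sim N_{(2)}$ and $M=N_{(3)}$. The second largest input of the core has size $\lesssim MK/N_0$. If one of the two largest inputs of the block is in a pair, that pair contributes at most $L^{-c}$. Consequently, (b) follows once we bound the core by
\begin{equation}\label{goal}
 K^{\beta-\sigma}(N_0/K)^cM^{-c}.
\end{equation}

\underline{Step 2: the $\ell^2$ bound.}
Suppose that all input weights are at most $N_j^{-\alpha}$. By Lemma~\ref{count}, the weighted $\ell^2$ norm of the core is at most
\begin{equation}\label{star}
 N_0^{\beta+\alpha}\prod_{i\ge1}N_{(i)}^{-\alpha}\prod_{i\ge4}N_{(i)}^{1/2}
 \sim K^{\beta-\alpha}\Big(\frac{N_0}K\Big)^{\beta+\alpha}M^{-1/2}\prod_{i\ge3}N_{(i)}^{\frac12-\alpha}.
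\end{equation}
The last product has at most $p-1$ factors.

If $\gamma<0$, take $\alpha=\sigma$. The power of $M$ is at most $(p-1)e-\frac12\le-c$, which gives \eqref{goal}.

Now let $\gamma\ge0$, and suppose that all inputs of the core are random. With $\alpha=s$, we obtain
\[
 K^{\beta-s}(N_0/K)^{\beta}M^\gamma .
\]
For $\beta=\sigma$ this is at most $K^{-\eta}$. Together with Step 1, this proves (c). If the core has fewer than $p$ inputs, then $M^\gamma$ improves to $M^{\gamma-2d}$. Since $K^{-s}M^\gamma\le K^{-\sigma}$, we then get \eqref{goal}. This covers (b) when all the free inputs lie in pairs.

\underline{Step 3: a free input in the core, with $\gamma\ge0$.}
Let $j$ be a free input of the core of maximal size $R=N_j$. Apply Lemma~\ref{tensor}(ii), with $0\in D_1$ and $j\in D_2$. We must consider all partitions of the core into two sides which separate $0$ from $j$.

By Schur's test, the squared norm of the indicator tensor is at most the product of the bounds of Lemma~\ref{count} for the two sides. That product omits the three largest sizes on \emph{each} side. It therefore omits the three largest sizes of the core, and at least one further size $S$. So we gain a factor $S^{-1/2}$ over \eqref{star}. There are three cases.

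\emph{The three largest indices are not all on the same side.} We can take $S=N_{(4)}$. With $\alpha=\sigma$, the bound is
\[
 K^{\beta-\sigma}(N_0/K)^\beta M^{e-\frac12}N_{(4)}^{(p-2)e-\frac12}.
\]
Since $e-\frac12\le-c$ and $(p-1)e-1\le-c$, this gives \eqref{goal}.

\emph{They are all on the side of $j$.} Then $0$ is not among them, and we can take $S\ge N_0$. With $\alpha=\sigma$, the bound is
\[
 K^{\beta-\sigma}\Big(\frac{N_0}K\Big)^{\beta+\sigma}N_0^{e-\frac12}M^{(p-2)e-\frac12}
 \le K^{\beta-\sigma}\Big(\frac{N_0}K\Big)^{\beta}M^{(p-1)e-1}.
\]
Here we used $e-\frac12=-\sigma$ and $K^{-\sigma}\le M^{-\sigma}$. Again \eqref{goal} follows.

\emph{They are all on the side of $0$.} Then $j$ is not among them, and we can take $S\ge R$. Each free input $l$ of the core has weight at most $N_l^{-s}R^{\gamma+\eta}$. Use \eqref{star} with $\alpha=s$, noting that $R^d$ is one of the factors in its last product. The bound is
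\[
 K^{\beta-s}\Big(\frac{N_0}K\Big)^\beta M^\gamma\Big(\frac RM\Big)^dR^{p(\gamma+\eta)-\frac12}
 \le K^{\beta-\sigma}\Big(\frac{N_0}K\Big)^\beta\Big(\frac RM\Big)^cR^{-c},
\]
by \eqref{num} and $d\ge\frac1{2(p-1)}$. This gives \eqref{goal} and completes the proof of (b).

\underline{Step 4: the terms $\cR_1$, $\cR_2$ and $\vartheta$.}
We use Lemma~\ref{tensor}(i). In $\cR_1$, two odd inputs equal $k_0$. Eliminating them reverses the sign of $k_0$ in both constraints, and multiplies its weight by at most $N_0^{-2\sigma}$. In $\cR_2$, the symbol itself is $O(N_0^{-2\sigma})$.

So in all three cases we have to bound an $\ell^2$ sum over $p-1$ frequencies, with equally many signs $+$ and $-$. Each frequency has weight at most $N_j^{-\sigma'}$, where $\sigma'=2\sigma-\rho=\sigma-2\eta$. Remove a maximal collection of pairings among all these frequencies. Each pair gives $N_j^{1/2-2\sigma'}\le N_j^{-c}$. The remaining family is empty or has at least four indices. In the second case, with $e'=e+2\eta$, Lemma~\ref{count} bounds its contribution by
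\[
 K^{2e'-1}M^{(p-3)e'-\frac12}\le K^{-c},
\]
because $(p-1)e'<1$. The largest size $N$ occurs either in a pair or in the remaining family. This proves (a).
\end{proof}

\subsection{The time-dependent estimates}
\begin{proof}[Proof of Proposition~\ref{time}]
\underline{Step 1: summation over $m$.}
Suppose that $\|\cT_{\vec N,m}\|\le A_\beta$ for all $m$, with output in $H^\beta$. Extend each free input to $\R$ and write it as
\[
 \int e^{it\lambda}\widehat v(\lambda)\,d\lambda,\qquad
 \int\|\widehat v(\lambda)\|_{H^\sigma}\,d\lambda\lesssim1 .
\]
Then $\cT_{\vec N}$ is a superposition, with bounded total weight, of functions $\sum_{|m|\lesssim N^2}e^{it(\lambda-m)}y_m$ with $\|y_m\|_{H^\beta}\le A_\beta$. Uniformly in $\lambda$, we have
\[
 \sum_{|m|\lesssim N^2}\jb{\lambda-m}^{2b'-2}\lesssim N^{2(2b'-1)},\qquad
 \sum_{|m|\lesssim N^2}\jb{\lambda-m}^{-1}\lesssim\log(2N).
\]
Using Plancherel's theorem with a smooth time cutoff for the first norm, and integrating directly for the second, we get
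\[
 \|\cT_{\vec N}\|_{H^{b'-1}(J;H^\sigma)}\lesssim N^{2b'-1}A_\sigma,\qquad
 \Big\|\int_J\cT_{\vec N}\,dt\Big\|_{H^\rho}\lesssim\log(2N)\,A_\rho .
\]
By our choice of parameters, this settles cases (a) and (c) of Proposition~\ref{block}. In case (b), it gives \eqref{t1} when $L\ge N^{\eta/(2p)}$, and \eqref{t2} when $L\ge N^{1/(8p)}$.

\underline{Step 2: a single high frequency input.}
It remains to treat $\cP$ when $N$ is large and $L\le N^{1/(8p)}$. Exactly one input $j$ then has size $\sim N$, and $N_0\sim N$. Fix the other inputs, for which there are $O(L^{p-1})$ choices, and let $h$ be their signed sum. The Wick product factorizes. So the $k$-th coefficient of the output is
\[
 e^{-it\Omega(k)}B(t)\,a_{k_j}^{\iota_j}(t),\qquad k_j=\iota_j(k-h),
\]
where $B$ does not depend on $k$. Since $H^b$ is an algebra, $\|B\|_{H^b(J)}\lesssim\Xi^{p-1}$.

If $j$ is odd, then $h\ne0$ because $\nu=0$, and $\Omega(k)=-2hk+\text{const}$. If $j$ is even, then $\Omega(k)=-k^2-(k-h)^2+\text{const}$. The constants are $O(L^2)$. In both cases $|\Omega(k)|\gtrsim N$, and $k\mapsto\Omega(k)$ is at most two-to-one.

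For \eqref{t1}, we use
\[
 \|e^{-it\Omega}f\|_{H^{b'-1}}\lesssim|\Omega|^{b'-1}\|f\|_{H^b}.
\]
The high input has norm $\lesssim\Xi N^{\frac12-\eta+\eps_0}$ in $X(J)$, whether it is free or random. The total is $\Xi^pL^{p-1}N^{b'-\frac12-\eta+\eps_0}$. This is acceptable when $L\le N^{\eta/(2p)}$.

For \eqref{t2}, multiplication by $\one_J$ is bounded on $H^{1/4}(\R)$. Therefore
\begin{equation}\label{sharp}
 \sum_{m\in\Z}\jb m^{1/2}\Big|\int_Je^{-itm}f(t)\,dt\Big|^2\lesssim\|f\|_{H^b(J)}^2 .
\end{equation}
If the high input is free, apply \eqref{sharp} for each $k$, with $f=Ba_{k_j}^{\iota_j}$. This gives the bound $\Xi^pN^{\rho-\sigma-\frac14}$.

If the high input is random, bound its coefficients by $\Xi N^{-s+\eps_0}$. Then sum in $k$ using \eqref{sharp} with $f=B$, which is possible because $\Omega$ is at most two-to-one. This gives $\Xi^pN^{\rho-s+\eps_0-\frac14}$.

Since $L^{p-1}\le N^{1/8}$, the total in either case is $\lesssim\Xi^pN^{2\eta+\eps_0-\frac18}$. This completes the proof.
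\end{proof}

\appendix
\section{Construction and properties of the flow}\label{s:app}

\begin{prop}\label{cauchy}
Let $\phi\in\Sigma$, $t_0\in\R$ and $h\in H^\sigma$. The problem
\[
 i\p_ty=\cN(\phi+y),\qquad y(t_0)=h,
\]
has a unique maximal solution which is locally in $X$. Its time of existence is bounded below in terms of $\phi$ and $\|h\|_{H^\sigma}$ only. On a compact interval $J$ of existence, the solution persists for nearby data and depends smoothly on $h$ in $X(J)$. The linearized equation, with a source term in $X(J)$ in its integral formulation, is uniquely solvable from any time of $J$.
\end{prop}

\begin{proof}
For $t_0\in J$ and $|J|\le1$, we have the standard estimate \cite{GTV}
\[
 \Big\|\int_{t_0}^{\,\cdot}f\Big\|_{H^b(J;H^\sigma)}\lesssim|J|^{b'-b}\|f\|_{H^{b'-1}(J;H^\sigma)} .
\]
By \eqref{t1}, $\cN(\phi+\cdot)$ is a polynomial whose multilinear coefficients are bounded uniformly in $J$. So the Duhamel map is a contraction on a ball of $X(J)$, once $|J|$ is small in terms of $\phi$ and $\|h\|_{H^\sigma}$. The same estimates give uniqueness, smooth dependence, and the solvability of the linearized equation on short intervals. A compact interval of existence is covered by finitely many such intervals.
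\end{proof}

\begin{proof}[Proof of Proposition~\ref{flow}]
Define $I(\phi)$ and $\Phi(t)\phi$ by \eqref{eqv} and \eqref{Phi}. They are measurable in $\phi$, since they are obtained by Picard iteration. The phase $\theta$ is continuous, because \eqref{t2} gives uniform convergence of the series defining it.

Let $n$ be dyadic. By Section~\ref{s:red}, the equations for $v_n$ and $\theta_n$ are obtained from \eqref{eqv} by discarding some blocks with $N>n$. By Proposition~\ref{time}, the discarded terms have multilinear norms $O(n^{-\delta/2})$. The contraction argument above, iterated over a compact $J\subset I(\phi)$ containing $0$, gives $v_n\to v$ in $X(J)$. Then \eqref{t2} gives $\theta_n\to\theta$ uniformly on $J$. Since $\sigma>s-\frac12$, it follows that $u_n\to\Phi(\cdot)\phi$ in $C(J;H^r)$ for every $r<s-\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} N.~Barashkov and M.~Gubinelli, \emph{The $\Phi^4_3$ measure via Girsanov's theorem}, Electron. J. Probab. 26 (2021).

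\bibitem{B94} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{B96} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996), 421--445.

\bibitem{Coe} J.~Coe, \emph{Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schr\"odinger equations}, arXiv:2611.03065.

\bibitem{CT} J.~Coe and L.~Tolomeo, \emph{Sharp quasi-invariance threshold for the cubic Szeg\H{o} equation}, arXiv:2404.14950.

\bibitem{DNY} Y.~Deng, A.~R. Nahmod and H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022), 539--686.

\bibitem{FT} J.~Forlano and L.~Tolomeo, \emph{Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations}, arXiv:2205.11453.

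\bibitem{GTV} J.~Ginibre, Y.~Tsutsumi and G.~Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.

\bibitem{Ka} C.~Kaneshiro, \emph{A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue}, arXiv:2512.02250.

\bibitem{K1} A.~Knezevitch, \emph{Transport of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, NoDEA 32 (2025); arXiv:2406.07116.

\bibitem{K2} A.~Knezevitch, \emph{Qualitative quasi-invariance of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, arXiv:2502.17094.

\bibitem{K3} A.~Knezevitch, \emph{Quantitative quasi-invariance of Gaussian measures below the energy level for the 1D generalized nonlinear Schr\"odinger equation and application to global well-posedness}, arXiv:2506.12582.

\bibitem{Ku} S.~Kusuoka, \emph{The nonlinear transformation of Gaussian measure on Banach space and its absolute continuity (I)}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982).

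\bibitem{LP} F.~Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris 303 (1986), 289--292.

\bibitem{OS} T.~Oh and K.~Seong, \emph{Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation in negative Sobolev spaces}, J. Funct. Anal. 281 (2021), 109150.

\bibitem{OT} T.~Oh and N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, Probab. Theory Related Fields 169 (2017), 1121--1168.

\bibitem{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia, \emph{Transport of Gaussian measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann. 378 (2020), 389--423.

\bibitem{Ra} R.~Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974), 166--187.

\bibitem{ST} C.~Sun and N.~Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the 3d energy critical nonlinear Schr\"odinger equation}, arXiv:2308.12758.

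\bibitem{Tz} N.~Tzvetkov, \emph{Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015), e28.

\bibitem{UZ} A.~S. \"Ust\"unel and M.~Zakai, \emph{Transformation of Measure on Wiener Space}, Springer, 2000.

\bibitem{XYZ} F.~Xu, B.~Yang and L.~Zhang, \emph{Sharp Strichartz estimates and global well-posedness for the periodic quintic nonlinear Schr\"odinger equation}, arXiv:2612.46708.

\end{thebibliography}

\end{document}
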